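# Exactly localized travelling wavepackets in nonintegrable lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A wavepacket moving through a nonlinear lattice is in resonance with linear waves and is expected to radiate. We prove that the three standard nonintegrable chains nevertheless carry exponentially localized wavepackets which travel forever and emit nothing. Such exact travelling breathers exist in every Fermi–Pasta–Ulam chain with an even hard potential, in Klein–Gordon chains including the weakly coupled Frenkel–Kontorova model, and in the discrete nonlinear Schrödinger equation at every speed in an explicit interval. For the Schrödinger nonlinearity $|u|^{2\sigma}u$ with $1\le\sigma<3$ we obtain such solutions with arbitrarily small $\ell^2$ norm. This disproves Weinstein's decay conjecture in dimension one and shows that the exponent $\sigma=3$ of Stefanov and Kevrekidis is sharp. We also obtain a superposition principle on infinite time intervals. The proof shows that if a single wavepacket radiates, then the radiation of two wavepackets cancels exactly along a sequence of amplitudes. It needs no asymptotic formula for the radiation.

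## 1. Introduction

We study three chains on $\mathbb Z$: the Fermi–Pasta–Ulam (FPU) chain, the Klein–Gordon chain and the discrete nonlinear Schrödinger equation (DNLS),

$$\ddot w_n=V'(w_{n+1}-w_n)-V'(w_n-w_{n-1}),\tag{1.1}$$

$$\ddot u_n+V'(u_n)=\gamma(u_{n+1}-2u_n+u_{n-1}),\qquad\gamma>0,\tag{1.2}$$

$$i\dot u_n+u_{n+1}-2u_n+u_{n-1}+|u_n|^{2\sigma}u_n=0.\tag{1.3}$$

Babin and Figotin [2] showed that wavepackets in such systems behave like particles, with no need for integrability. Suppose the nonlinearity is cubic and the packets have amplitude $\varepsilon$, width $1/\varepsilon$ and different group velocities. Then generic packets evolve independently for times of order $\varepsilon^{-2}$, up to a relative error $O(\varepsilon^{1-\delta})$. On this time scale a single packet may follow a soliton of the nonlinear Schrödinger equation (NLS), see [11]. An extension to infinite times is mentioned in [2], conditionally on uniform estimates. It leads to a more basic question: *can a moving wavepacket in a nonintegrable lattice keep its identity forever?*

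This is the problem of exact travelling discrete breathers [1, 8, 9]. A standing breather can exist because its frequency and harmonics avoid the linear spectrum [17]. An FPU solitary wave can exist because it is faster than all linear waves [10, 20]. A moving wavepacket has neither protection. In its own frame its frequency always meets the linear spectrum.

Iooss and Kirchgässner [13], James and Sire [14], and Iooss and James [12] constructed travelling breathers for (1.2) and (1.1) with exponentially small oscillating tails which do not decay. Lombardi's theory [16] indicates that the tail of a single hump cannot in general be removed. For (1.3), Bernier and Faou [4] constructed approximate travelling waves which persist for long times. Pelinovsky and Rothos [21] reduced the problem near the maximal speed to a third-order NLS equation, whose localized solutions are known from formal and numerical work [5, 23]. To our knowledge, the existence of breathers without tails has been established only for integrable or specially designed lattices, such as those in [9]. We prove it for (1.1)–(1.3) themselves.

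The result also bears on dispersion. Weinstein [24] proved that for $\sigma\ge2$ the ground states of (1.3) have $\ell^2$ norm bounded away from zero, and he conjectured that small solutions then decay. Stefanov and Kevrekidis [22] proved the decay for $\sigma\ge3$. We show that it fails in the whole remaining range $2\le\sigma<3$.

The physical reason for our results is destructive interference. Let a packet with wavenumber $k$ radiate at a single wavenumber $q$, and place a second packet at a distance $L$ from it. The two emitted waves differ in phase by roughly $(q-k)L$. The distance is not free, since it is fixed by the balance between the force acting through the tails of the packets and the pressure of the radiation between them. But $L\gg1/\varepsilon$ in any case. So the phase difference is unbounded as $\varepsilon\to0$, and it should pass infinitely often through the value at which the waves cancel.

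This mechanism is known. It underlies the formal construction of bound states by Calvo and Akylas [5]. Its dynamical counterpart is the cascade of multi-round homoclinic orbits near a given saddle-center loop, found by Mielke, Holmes and O'Reilly [18]. Baldomá, Giralt and Guardia [3] obtained two-round homoclinic orbits in celestial mechanics from an asymptotic formula for an exponentially small splitting. Our proof uses no such formula, and it applies to real lattices, where the phase of the packet is an additional unknown. Its ingredients are as follows.

- Reversibility determines the *phase* of the radiated wave, however small its amplitude is. If the amplitude is zero, we already have a breather.
- A conserved flux controls the solution between the packets and confines their relative phase to a half circle.
- For real lattices two matching conditions must be met at once. We follow a continuum on which the first holds, and show that the second changes sign along it.

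Section 2 states the results. Section 3 reduces the problem to an ordinary differential equation, and Section 4 studies a single wavepacket. The general existence theorem is proved in Section 5 and the lattice theorems in Section 6. Section 7 gives a further example and describes what remains open. Notation is listed at the end.

## 2. Statement of results

### 2.1. Main definitions and statements for lattice equations

In (1.1) and (1.2) we assume that $V\in C^4$ is even and that

$$V'(u)=u+\chi u^3+o(u^3),\qquad\chi\ne0 .$$

The potential is called *hard* if $\chi>0$ and *soft* if $\chi<0$.

**Definition 2.1 (travelling breather).** A nonzero solution $u_n(t)$, $t\in\mathbb R$, is an *exact travelling breather* with velocity $v\neq0$ if

$$|u_n(t)|\le Ce^{-\delta|n-vt|},\qquad u_{n+1}(t+1/v)=\vartheta\,u_n(t)$$

for some $C,\delta>0$ and some constant $\vartheta$ with $|\vartheta|=1$.

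The breathers below are modulated plane waves whose envelope consists of one or two NLS solitons. They are described precisely in Theorem 2.10.

**Theorem 2.2 (Fermi–Pasta–Ulam chain).** *Let $\chi>0$ and $v_*=\max_{s\ge\pi/2}|\cos s|/s=0.3365\ldots$. Then (1.1) has a sequence of exact travelling breathers with $\vartheta=-1$, whose amplitudes tend to $0$ and whose velocities tend to $v_*$.*

This includes the FPU $\beta$-model. The speed of sound is $1$, so these waves are subsonic.

**Theorem 2.3 (Klein–Gordon chain).** *Let either $\chi>0$ and $\gamma>0$, or $\chi<0$ and $0<\gamma\le1/20$. Then (1.2) has a sequence of exact travelling breathers whose amplitudes tend to $0$ and whose velocities tend to a positive limit.*

The second case includes the Frenkel–Kontorova model $V'(u)=\sin u$.

Let $k_0\in(0,\pi/2)$ be the solution of $(3\pi/2-k_0)\tan k_0=1$, and put $v_0=2\sin k_0=0.434\ldots$. The maximal group velocity of (1.3) is $2$.

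**Theorem 2.4 (DNLS).** *Let $\sigma\ge1$. For every $v$ with $v_0<|v|<2$, equation (1.3) has a sequence of exact travelling breathers with velocity $v$ whose amplitudes tend to $0$.*

**Theorem 2.5 (failure of small data decay).** *Let $1\le\sigma<3$. For every $\delta>0$, equation (1.3) has an exact travelling breather with*

$$\|u(t)\|_{\ell^2}<\delta,\qquad\inf_{t\in\mathbb R}\|u(t)\|_{\ell^\infty}>0 .$$

By [22], for $\sigma\ge3$ every solution with sufficiently small $\ell^2$ norm tends to zero in $\ell^\infty$. Hence *the threshold for small data decay in $\ell^2$ is exactly $\sigma=3$*. Smallness in $\ell^1$ is a stronger assumption and gives decay for lower powers [19]. The substitution $u_n\mapsto(-1)^ne^{-4it}\bar u_n$ shows that Theorems 2.4 and 2.5 also hold with the opposite sign of the nonlinearity.

To state the superposition principle, consider (1.1), (1.2), or (1.3) with $\sigma=1$. Let the state $Z$ be $(u,\dot w)$, $(u,\dot u)$ or $u$ respectively, where in the FPU case $u_n=w_{n+1}-w_n$.

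**Theorem 2.6 (superposition for infinite times).** *Fix $N$, $C_0$ and $\tau>0$. Let $Z^1,\dots,Z^N$ be solutions in $\ell^2$ such that*

$$|u^j_n(t)|\le C_0\varepsilon\sum_{l=1}^2e^{-\varepsilon|n-v_jt-y_{jl}|},\qquad|v_j-v_{j'}|\ge1/C_0\quad(j\ne j').$$

*Let $t_*$ be the last time at which two centers $v_jt+y_{jl}$ with different $j$ coincide. If $\varepsilon$ is small enough, there is a solution $Z$ with*

$$\Big\|Z(t)-\sum_jZ^j(t)\Big\|_{\ell^2}\le C\varepsilon^{3/2}\min\{1,e^{-c\varepsilon(t-t_*)}\}\qquad\text{for all }t\ge t_*-\tau\varepsilon^{-2}.$$

*The constants $C,c>0$ do not depend on $\varepsilon$ or on the $y_{jl}$.*

For a cubic nonlinearity, the hypotheses hold for any small breather from Theorems 2.2–2.4 together with a translate of its mirror image. These have norm of order $\varepsilon^{1/2}$. So, for suitably prepared data, the relative error is $O(\varepsilon)$ on an infinite interval and tends to zero as $t\to\infty$.

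### 2.2. Main statement for general profile equations

The existence theorems follow from one result on the *profile equation*

$$U=m_\varepsilon(-i\partial_y)F(U),\qquad y\in\mathbb R.\tag{2.1}$$

A *localized solution* is a continuous, exponentially decaying $U$ such that $\widehat U(\xi)=m_\varepsilon(\xi)\widehat{F(U)}(\xi)$ at all real $\xi$ other than the poles of $m_\varepsilon$.

We treat two cases together. In the *complex case* $U$ takes values in $\mathbb K=\mathbb C$ and we set $\Pi z=z$. In the *real case* it takes values in $\mathbb K=\mathbb R$ and we set $\Pi z=2\operatorname{Re}z$.

**Condition 2.7 (nonlinearity).** The map $F:\mathbb K\to\mathbb K$ is $C^1$, and $F(u)$ is $u$ times a real function of $|u|$. For some $\sigma\ge1$ and $F_0(u)=|u|^{2\sigma}u$, we have $DF(u)-DF_0(u)=o(|u|^{2\sigma})$ as $u\to0$.

**Condition 2.8 (one resonance).** There are $d,k,q>0$ such that the following holds for all small $\varepsilon>0$.

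1. The symbol $m_\varepsilon$ is meromorphic near the strip $|\operatorname{Im}\xi|\le d$ and real on the real axis. In the real case it is even.
2. Its poles in the strip are simple. They are exactly $k_\varepsilon\pm i\varepsilon$ and $q_\varepsilon$, together with their negatives in the real case. Here $k_\varepsilon,q_\varepsilon$ are real and continuous in $\varepsilon$, and they tend to $k,q$ as $\varepsilon\to0$.
3. At the points of the strip at distance at least $d/2$ from the limits of the poles, $m_\varepsilon(\xi)$ is continuous in $\varepsilon$ and $|m_\varepsilon(\xi)|\le C/(1+|\xi|)$.
4. The residues $p_\varepsilon$ at $k_\varepsilon-i\varepsilon$ and $\rho_\varepsilon$ at $q_\varepsilon$ are continuous in $\varepsilon$, and

$$|p_\varepsilon|\to\infty,\qquad p_\varepsilon/|p_\varepsilon|\to i,\qquad\rho_\varepsilon/|p_\varepsilon|\to0 .$$

The poles near $k$ describe the wavepacket and the pole near $q$ describes the radiation. The requirement $p_\varepsilon/|p_\varepsilon|\to i$ means that the NLS equation for the envelope is focusing. We write $\lambda_\varepsilon=q_\varepsilon/k_\varepsilon$ and $\lambda=q/k$.

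**Condition 2.9 (separation).** In the complex case, $|q_\varepsilon-k_\varepsilon|/\varepsilon\to\infty$. In the real case, $\lambda<4/3$, $\lambda\ne1$, and $\lambda_\varepsilon$ has bounded variation near $\varepsilon=0$.

Define

$$c_\sigma=\frac1{2\pi}\int_0^{2\pi}e^{-i\varphi}F_0(\Pi e^{i\varphi})\,d\varphi>0,\qquad\alpha=\Big(\frac{\varepsilon}{2c_\sigma|p_\varepsilon|}\Big)^{1/(2\sigma)},$$

and let $Q(x)=(\sigma+1)^{1/(2\sigma)}\operatorname{sech}^{1/\sigma}(\sigma x)$, so that $Q''=Q-Q^{2\sigma+1}$.

**Theorem 2.10 (localized profiles).** *Assume Conditions 2.7–2.9. Then (2.1) has a localized solution $U$ for every $\varepsilon$ in a sequence tending to zero. For each such $\varepsilon$ there are $I\in\{1,2\}$ and real $y_l,\theta_l$ such that*

$$|U(y)|\le C\alpha\sum_{l=1}^Ie^{-\varepsilon|y-y_l|},\tag{2.2}$$

$$\sup_y\Big|U(y)-\alpha\sum_{l=1}^IQ(\varepsilon(y-y_l))\,\Pi e^{i(k_\varepsilon y+\theta_l)}\Big|=o(\alpha).\tag{2.3}$$

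*Along those $\varepsilon$ for which $I=2$, we have $\varepsilon|y_1-y_2|\to\infty$.*

From now on constants do not depend on $\varepsilon$. The symbol $o(1)$ refers to $\varepsilon\to0$ and is uniform in the phase $\theta$ introduced in Section 4.

## 3. Reduced equation

### 3.1. Modal form

Subtract from $m_\varepsilon$ its principal parts at the poles in the strip, and call the difference $\widehat K$. The sum of the principal parts is the Cauchy integral of $m_\varepsilon$ over the boundary of the union of the discs in Condition 2.8(3). Hence $|\widehat K(\xi)|\le C/(1+|\xi|)$ on the lines $\operatorname{Im}\xi=\pm d$. The Paley–Wiener theorem gives $\|e^{d|y|}K\|_{L^2}\le C$. Since $\widehat K$ is real on the real axis, we obtain

$$\int e^{d|y|/2}|K(y)|\,dy\le C,\qquad K(-y)=\overline{K(y)}.\tag{3.1}$$

The kernel depends continuously on $\varepsilon$ in this norm, and it is real in the real case.

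To each of the poles $\xi_j=k_\varepsilon-i\varepsilon,\ k_\varepsilon+i\varepsilon,\ q_\varepsilon$, with residues $r_j=p_\varepsilon,\ \bar p_\varepsilon,\ \rho_\varepsilon$, we attach an amplitude $Y_j$. Consider the system

$$Y_j'=i\xi_jY_j+ir_jF(U),\qquad U=\Pi(Y_1+Y_2+Y_3)+K*F(U).\tag{3.2}$$

Taking Fourier transforms shows that every exponentially decaying solution of (3.2) gives a localized solution of (2.1). In the real case $\bar Y_j$ accounts for the pole $-\bar\xi_j$, whose residue is $-\bar r_j$.

We rescale by $x=\varepsilon y$, $U=\alpha u$, $(Y_1,Y_2,Y_3)=\alpha(a,b,\eta c)$, and use the notation

$$\kappa=\frac{k_\varepsilon}{\varepsilon}\to\infty,\qquad\eta=\Big|\frac{\rho_\varepsilon}{p_\varepsilon}\Big|^{1/2}\to0,\qquad\zeta=\frac{-ip_\varepsilon}{|p_\varepsilon|}\to1,\qquad\varsigma=\operatorname{sign}\rho_\varepsilon .$$

The sign $\varsigma$ does not depend on $\varepsilon$, because $\rho_\varepsilon$ is real, continuous and nonzero. Fix a smooth, compactly supported cutoff $\Psi$ equal to $1$ on $[0,5Q(0)]$, and set

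$$F_\varepsilon(u)=\frac{\Psi(|u|)F(\alpha u)}{c_\sigma\alpha^{2\sigma+1}} .$$

Then $F_\varepsilon\to F_*:=\Psi(|u|)F_0(u)/c_\sigma$ in $C^1$, and $|DF_\varepsilon(u)|\le C\min\{1,|u|^2\}$. For solutions with $|u|\le5Q(0)$, system (3.2) is equivalent to

$$a'=(1+i\kappa)a-\tfrac12\zeta f,\qquad b'=(-1+i\kappa)b+\tfrac12\bar\zeta f,\qquad c'=i\lambda_\varepsilon\kappa c+\tfrac i2\varsigma\eta f,\tag{3.3}$$

$$u=\Pi(a+b+\eta c)+G*f,\qquad f=F_\varepsilon(u),\tag{3.4}$$

where $G(x)=K(x/\varepsilon)/(2|p_\varepsilon|)$. By (3.1), for fixed $M$ and small $\varepsilon$,

$$\int(1+|x|)e^{M|x|}|G(x)|\,dx\le C\varepsilon.\tag{3.5}$$

We abbreviate (3.3) as $z'=\Lambda z+gf$, where $z=(a,b,c)$. The vector $g$ is bounded, and the diagonal matrix $\Lambda$ satisfies $|e^{\Lambda x}|\le e^{|x|}$.

### 3.2. Reduction to an ordinary differential equation

The next lemma is a Lipschitz version of the center manifold reductions in [7, 13].

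**Lemma 3.1 (reduction).** *For small $\varepsilon$ there is a map $h:\mathbb C^3\to\mathbb K$, continuous in $\varepsilon$, with $h(0)=0$ and Lipschitz constant $O(\varepsilon)$, such that every solution of*

$$z'=\Lambda z+gf(z),\qquad f(z):=F_\varepsilon\big(\Pi(a+b+\eta c)+h(z)\big),\tag{3.6}$$

*solves (3.3)–(3.4) with $u=\Pi(a+b+\eta c)+h(z)$. If $z(x)$ solves (3.6), then so do $\vartheta z(x)$, for $\vartheta\in\mathbb K$ with $|\vartheta|=1$, and $Rz(-x)$, where*

$$R(a,b,c)=(\bar b,\bar a,\bar c).$$

**Proof.** Fix $z^0\in\mathbb C^3$. For continuous $u$ with $\|u\|=\sup e^{-M|x|}|u(x)|<\infty$, put

$$z(x)=e^{\Lambda x}z^0+\int_0^xe^{\Lambda(x-x')}gF_\varepsilon(u(x'))\,dx'$$

and substitute this in the right side of (3.4). The resulting map of $u$ has Lipschitz constant at most $C/(M-1)+C\varepsilon$. We fix $M$ so that this is below $1/2$ for small $\varepsilon$. The unique fixed point is continuous in $\varepsilon$, is uniformly Lipschitz in $z^0$, and vanishes for $z^0=0$.

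Set $h(z^0)=(G*F_\varepsilon(u))(0)$. Its Lipschitz constant is $O(\varepsilon)$ by (3.5). Translation invariance and uniqueness give $(G*F_\varepsilon(u))(x)=h(z(x))$ for all $x$. Thus $z$ is the unique solution of (3.6) with $z(0)=z^0$.

Finally, (3.3)–(3.4) is invariant under $(z,u)\mapsto\vartheta(z,u)$ and under $(z,u)(x)\mapsto(Rz,\bar u)(-x)$. By uniqueness (3.6) inherits both symmetries. ∎

We shall often use the bound

$$|f(z)-f(\tilde z)|\le C\min\{1,|z|^2+|\tilde z|^2\}\,|z-\tilde z|.\tag{3.7}$$

**Lemma 3.2 (flux).** *If a solution of (3.6) tends to $0$ as $x\to-\infty$, then for all $x$*

$$\big|2\operatorname{Im}(a\bar b)+\varsigma\lambda|c|^2\big|\le o(1)\,|z|^2.\tag{3.8}$$

**Proof.** Write $\langle f,w\rangle=\operatorname{Re}(f\bar w)$. By (3.3),

$$2\bar\zeta(a\bar b)'=a\bar f-f\bar b,\qquad(|c|^2)'=-\varsigma\eta\langle f,ic\rangle .$$

It follows that

$$\langle f,(a+b+\eta c)'\rangle=H',\qquad H=2\operatorname{Re}\big((1+i\kappa)\bar\zeta a\bar b\big)-\varsigma\lambda_\varepsilon\kappa|c|^2 .$$

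Along the solution $f$ is locally Lipschitz. The proof of Lemma 3.1 and equation (3.6) give $|f(x+s)|+\varepsilon|f'(x+s)|\le Ce^{M|s|}|z(x)|$. Define

$$J(x)=\int_{\mathbb R}\int_0^{x'}\big\langle f(x+s),G(x')f'(x+s-x')\big\rangle\,ds\,dx'.$$

Since $G(-x)=\overline{G(x)}$, we have $J'=\langle G*f,f'\rangle-\langle f,G*f'\rangle$. Hence

$$2\langle f,G*f'\rangle=\big(\langle f,G*f\rangle-J\big)'.$$

By Condition 2.7, $F_\varepsilon=\nabla W$ for a function $W$ with $W(0)=0$. Insert (3.4) in the identity $W(u)'=\langle f,u'\rangle$. This shows that

$$\Pi(1)H+\tfrac12\langle f,G*f\rangle-\tfrac12J-W(u)$$

is constant. By (3.5) the last three terms are $O(|z(x)|^2)$. Letting $x\to-\infty$ shows that the constant is zero, so $H=O(|z|^2)$. Dividing by $\kappa$ gives (3.8). ∎

## 4. Properties of a single wavepacket

### 4.1. Solutions decaying on one side

Put $a_*=(Q+Q')/2$, $b_*=(Q-Q')/2$, and $s_*=\lim_{x\to-\infty}e^{-x}Q(x)>0$.

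**Lemma 4.1.** *For small $\varepsilon$ and every $\theta\in\mathbb R$, equation (3.6) has a solution $z_\theta=(a,b,c)$, continuous in $(\theta,\varepsilon)$, with the following properties.*

1. *For $x\le0$, we have $|a|\le Ce^x$ and $|b|+|c|\le Ce^{3x}$.*
2. *As $\varepsilon\to0$, we have $e^{-i(\kappa x+\theta)}(a,b)\to(a_*,b_*)$ and $c\to0$, uniformly in $\theta$ and locally uniformly in $x\in\mathbb R$.*
3. *The numbers $e^{-i\theta}a(0)$ and $e^{-i\theta}b(0)$ are complex conjugate.*
4. *$z_{\theta+\pi}=-z_\theta$.*

**Proof.** For $s\in\mathbb C$ with $|s|\le2s_*$, consider

$$z(x)=e^{\Lambda x}(e^{i\theta}s,0,0)+\int_{-\infty}^xe^{\Lambda(x-x')}gf(z(x'))\,dx'.\tag{4.1}$$

By (3.7), the right side is a contraction on the ball $\sup_{x\le-x_1}e^{-x}|z|\le3s_*$ if $x_1$ is a large constant. We continue the solution to $\mathbb R$ by (3.6). It is continuous in $(s,\theta,\varepsilon)$. By Gronwall's inequality, $z$ and its Lipschitz constant in $s$ are $O(e^x)$ on every half-line bounded above. The integral term in (4.1) and its Lipschitz constant are then $O(e^{3x})$. This gives (1).

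Let $(\tilde a,\tilde b)=e^{-i(\kappa x+\theta)}(a,b)$. Take any sequence along which $\varepsilon\to0$ and $s\to s_*$, with arbitrary phases $\theta$. The functions $\tilde a,\tilde b$ have locally bounded derivatives, so a subsequence converges locally uniformly. Also $c\to0$, because $\eta\to0$. Since $\kappa\to\infty$, the term $e^{-i(\kappa x+\theta)}f$ converges weakly to $\mathcal F(\tilde a+\tilde b)$, where

$$\mathcal F(A)=\frac1{2\pi}\int_0^{2\pi}e^{-i\varphi}F_*(\Pi(e^{i\varphi}A))\,d\varphi .$$

Note that $\mathcal F(A)=|A|^{2\sigma}A$ for $|A|\le2Q(0)$. The limit satisfies

$$\tilde a'=\tilde a-\tfrac12\mathcal F(\tilde a+\tilde b),\qquad\tilde b'=-\tilde b+\tfrac12\mathcal F(\tilde a+\tilde b),\tag{4.2}$$

and equals $(s_*e^x,0)+O(e^{3x})$ at $-\infty$. The same contraction argument shows that such a solution is unique. It is therefore $(a_*,b_*)$.

Now take two sequences $s\ne s'$ tending to $s_*$, with $(s-s')/|s-s'|\to\beta$. Divide the difference of the corresponding solutions by $|s-s'|$. We can repeat the preceding argument, because $F_\varepsilon\to F_*$ in $C^1$ and the Lipschitz constant of $h$ tends to zero. The quotient converges to the solution of the linearization of (4.2) which equals $(\beta e^x,0)+O(e^{3x})$ at $-\infty$. This solution is

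$$s_*^{-1}(\operatorname{Re}\beta\,\partial_x+i\operatorname{Im}\beta)(a_*,b_*).$$

Let $\mathcal E(s)=\tilde a(0)-\overline{\tilde b(0)}$, and define the real linear map

$$\mathcal L\beta=s_*^{-1}\big(Q''(0)\operatorname{Re}\beta+iQ(0)\operatorname{Im}\beta\big).$$

It is invertible, since $Q''(0)=-\sigma Q(0)\neq0$. We have shown that $\mathcal E(s_*)\to0$. We have also shown that $\mathcal E-\mathcal L$ has an arbitrarily small Lipschitz constant on a small disc about $s_*$, for small $\varepsilon$ and all $\theta$. So $s\mapsto s-\mathcal L^{-1}\mathcal E(s)$ is a contraction of a fixed such disc. Its fixed point is continuous in $(\theta,\varepsilon)$ and tends to $s_*$. This choice of $s$ gives (2) and (3), and (4) follows from uniqueness. ∎

### 4.2. The other side of the wavepacket

By (3.8) and (3.7) there are constants $C_1,C_2$ such that, along $z_\theta$,

$$|a|\le|b|\quad\Longrightarrow\quad|z|\le C_1|b|,\qquad|f|\le C_2|b|^3.\tag{4.3}$$

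Fix $x_0>0$ with $C_2b_*(x_0)^2\le1/4$. We have $|a_*|<b_*$ on $(0,\infty)$, so $|a(x_0)|<|b(x_0)|$ for small $\varepsilon$. Define the *turning point*

$$X=X(\theta,\varepsilon)=\inf\{x>x_0:\ |a(x)|=|b(x)|\}\in(x_0,\infty].$$

**Lemma 4.2 (turning point).** *We have $X\to\infty$ as $\varepsilon\to0$, and $|z_\theta(x)|\le Ce^{-|x|}$ for $x\le X$. On the set where $X$ is finite it is continuous, and there are continuous real functions $\psi,\Theta$ of $(\theta,\varepsilon)$ such that*

$$e^{-i\Theta}a(X)=\overline{e^{-i\Theta}b(X)},\tag{4.4}$$

$$\Theta=\theta+\kappa X+\tfrac12\psi+o(1),\qquad\big|\psi+\varsigma\tfrac\pi2\big|\le\tfrac\pi2+o(1).\tag{4.5}$$

*Moreover $\Theta(\theta+\pi,\varepsilon)=\Theta(\theta,\varepsilon)+\pi$.*

**Proof.** Lemma 4.1(2) gives $X\to\infty$. Between $x_0$ and $X$, (4.3) gives

$$|b'/b+1-i\kappa|\le\tfrac12C_2|b|^2 .$$

Thus the inequality $C_2|b|^2\le1/2$ persists, $|b|'\le-\frac34|b|$, and $b$ does not vanish. Consequently

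$$b(x)=b(x_1)\exp\big((-1+i\kappa)(x-x_1)+O(|b(x_1)|^2)\big),\qquad x_0\le x_1\le x\le X .$$

Taking $x_1=x_0$ and using (4.3) and Lemma 4.1, we get the bound on $z_\theta$. Letting first $\varepsilon\to0$ and then $x_1\to\infty$, we get, when $X$ is finite,

$$b(X)=s_*e^{-X}e^{i(\kappa X+\theta)}(1+o(1)).\tag{4.6}$$

At $X$ we have $(|a|^2-|b|^2)'\ge4|b|^2-2C_2|b|^4>0$. The crossing is transversal, so $X$ is continuous.

Write $a(X)=e^{i\psi}b(X)$. By (3.8) and (4.3), $\varsigma\sin\psi\le o(1)$. Hence $\psi$ has a continuous determination satisfying the second relation in (4.5). Let $\Theta$ be $\theta+\kappa X+\psi/2$ plus the principal argument of the factor $1+o(1)$ in (4.6). Then $e^{-i\Theta}b(X)=|b(X)|e^{-i\psi/2}$ and $e^{-i\Theta}a(X)=|b(X)|e^{i\psi/2}$, which is (4.4). The last claim follows from Lemma 4.1(4). ∎

### 4.3. The radiated wave

For the solution $z_0$ put $\mu=\mu(\varepsilon)=\operatorname{Im}c(0)$. This real number measures the radiation. The point of the next lemma is that its error is *relative* to $\mu$.

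**Lemma 4.3 (phase of the radiation).** *Let $\theta=0$ and $X<\infty$. Then $\mu\ne0$ and*

$$c(X)=2i\mu\,e^{i\lambda_\varepsilon\kappa X}(1+o(1)).\tag{4.7}$$

**Proof.** We compare $z_0$ with its mirror image $z^*(x)=Rz_0(-x)$, which also solves (3.6). By Lemma 4.1(1), for $x\ge0$,

$$|z^*|\le Ce^{-x},\qquad|a^*|+|c^*|\le Ce^{-3x}.$$

By Lemma 4.1(3), the difference $\Delta=z_0-z^*$ satisfies $\Delta(0)=(0,0,2i\mu)$. On $[0,X]$, Lemma 4.2 and (3.7) give $|f(z_0)-f(z^*)|\le Ce^{-2x}|\Delta|$. Gronwall's inequality yields $|\Delta|\le C|\mu|e^x$. The third equation in (3.3) then gives

$$\big|c(X)-c^*(X)-2i\mu e^{i\lambda_\varepsilon\kappa X}\big|\le C\eta|\mu|\int_0^Xe^{-x}\,dx\le C\eta|\mu|.$$

It remains to compare $c^*(X)$ with $\mu$. Since $|a(X)|=|b(X)|$, formula (4.6) shows that

$$\tfrac12s_*e^{-X}\le|a(X)|\le C|\mu|e^X+Ce^{-3X}.$$

As $X$ is large, $e^{-2X}\le C|\mu|$. Thus $\mu\ne0$ and $|c^*(X)|\le Ce^{-X}|\mu|=o(|\mu|)$. ∎

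## 5. Proof of the general existence theorem

Call $\varepsilon$ *admissible* if for some $\theta$ one of the following holds:

- $X(\theta,\varepsilon)=\infty$;
- $X<\infty$, and $\vartheta z_\theta(X)$ is a fixed point of $R$ for some $\vartheta\in\mathbb K$ with $|\vartheta|=1$.

In the first case $|z_\theta|\le Ce^{-|x|}$ on $\mathbb R$. In the second case the solution $z=\vartheta z_\theta$ satisfies $z(X+x)=Rz(X-x)$ by uniqueness. Then $u(X+x)=\overline{u(X-x)}$, and $|z|\le C(e^{-|x|}+e^{-|x-2X|})$.

In both cases, Lemma 4.1(2) and the exponential bound give

$$u(x)=Q(x)\,\Pi(\vartheta e^{i(\kappa x+\theta)})+o(1)\qquad\text{uniformly for }x\le X,$$

with $\vartheta=1$ in the first case. In particular $|u|\le5Q(0)$ everywhere, so the cutoff is inactive. We obtain a localized solution of (2.1) satisfying (2.2) and (2.3), with $y_1=0$ and, in the second case, $y_2=2X/\varepsilon$.

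It therefore suffices to show that admissible values accumulate at zero. Suppose that no $\varepsilon\in(0,\varepsilon_0]$ is admissible. We are free to decrease $\varepsilon_0$. Then $X$, $\psi$ and $\Theta$ are finite and continuous on $\mathbb R\times(0,\varepsilon_0]$. By Lemma 4.3, the continuous function $\mu$ has constant sign.

### 5.1. The complex case

Take $\theta=0$. By (4.5) and (4.7), the nonzero number $e^{-i\Theta}c(X)$ has an argument which is continuous in $\varepsilon$ and equals

$$(\lambda_\varepsilon-1)\kappa X+O(1)=\frac{q_\varepsilon-k_\varepsilon}{\varepsilon}X+O(1).$$

This is unbounded by Condition 2.9, so it lies in $\pi\mathbb Z$ for some $\varepsilon$. For that $\varepsilon$ the number $e^{-i\Theta}c(X)$ is real. Together with (4.4), this says that $e^{-i\Theta}z_0(X)$ is fixed by $R$, a contradiction.

### 5.2. The real case

Now the phase cannot be removed by a symmetry. Let $S(\theta,\varepsilon)=\operatorname{Im}c(X)$. If $\Theta=S=0$ at some point, then $z_\theta(X)$ is fixed by $R$. So our assumption implies that $S\ne0$ wherever $\Theta=0$.

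Since $0<\lambda<4/3$ and $\lambda\ne1$, we have $0<|\lambda-1|<1-\lambda/2$. Before choosing $\varepsilon_0$, fix $\delta>0$ and a positive integer $L$ such that

$$\pi|\lambda-1|+2\delta<\pi(1-\lambda/2),\qquad L(\pi|\lambda-1|-\delta)>2\pi.\tag{5.1}$$

**Step 1: a continuum on which $\Theta=0$.** Let $0<\varepsilon'<\varepsilon_0$. On the strip $\mathbb R\times[\varepsilon',\varepsilon_0]$ the function $\Theta-\theta$ is continuous and periodic in $\theta$, hence bounded. So $\Theta$ is negative far to the left and positive far to the right. We use two classical facts of plane topology.

- The zero set of such a function contains a compact connected set $\Gamma$ meeting both boundary lines. This is the Leray–Schauder continuation principle [15] in one dimension.
- A compact connected set meeting both boundary lines separates the left end of the strip from the right end.

The function $S$ has constant sign on $\Gamma$.

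All zeros of $\Theta(\cdot,\varepsilon_0)$ lie in $\theta>-\pi j_0$, for a positive integer $j_0$ independent of $\varepsilon'$. By (4.5), the zeros of $\Theta(\cdot,\varepsilon')$ tend to $-\infty$ as $\varepsilon'\to0$. Given any $j_1>j_0$, we can therefore choose $\varepsilon'$ so that $\Gamma$ meets every line $\theta=-\pi j$ with $j_0\le j\le j_1$. Let $(-\pi j,\varepsilon_j)$ be the highest point of $\Gamma$ on that line.

**Step 2: the sequence $\varepsilon_j$ is nonincreasing.** The translate $\Gamma'=\Gamma+(\pi,0)$ lies in $\{\Theta=\pi\}$, so it is disjoint from $\Gamma$. It is connected and contains a point to the right of all of $\Gamma$. Hence it lies in the component of the complement of $\Gamma$ which contains the right end.

The segment $\{-\pi j\}\times(\varepsilon_j,\varepsilon_0]$ misses $\Gamma$ and is joined to the left end along the upper boundary line. It therefore misses $\Gamma'$. Since $(-\pi j,\varepsilon_{j+1})\in\Gamma'$, we get $\varepsilon_{j+1}\le\varepsilon_j$.

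**Step 3: a forbidden arc.** In this step $o(1)$ refers to $\varepsilon_0\to0$. At the point $(-\pi j,\varepsilon_j)$ we have $z_\theta=(-1)^jz_0$. By (4.5) we also have $\kappa X=\pi j-\psi/2+o(1)$ there. Lemma 4.3 gives

$$S=2\mu\Big(\cos\big(\phi_j-\tfrac12\lambda\psi\big)+o(1)\Big),\qquad\phi_j=\pi j(\lambda_{\varepsilon_j}-1).$$

The signs of $S$ and $\mu$ do not depend on $j$, and $\psi$ lies in a fixed interval of length $\pi+o(1)$. So all the $\phi_j$ lie, modulo $2\pi$, in one arc of length $\pi+\lambda\pi/2+o(1)$. By (5.1), for small $\varepsilon_0$ *they avoid an arc of length greater than $\pi|\lambda-1|+\delta$*.

**Step 4: the arc cannot be avoided.** We have

$$\phi_{j+1}-\phi_j=\pi(\lambda_{\varepsilon_{j+1}}-1)+\pi j(\lambda_{\varepsilon_{j+1}}-\lambda_{\varepsilon_j}).$$

Call $j$ *bad* if this differs from $\pi(\lambda-1)$ by more than $\delta$. For small $\varepsilon_0$ we have $\pi|\lambda_\varepsilon-\lambda|\le\delta/2$. A bad index then satisfies $|\lambda_{\varepsilon_{j+1}}-\lambda_{\varepsilon_j}|>\delta/(2\pi j_1)$. By Step 2, the number of bad indices is at most

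$$\frac{2\pi j_1}{\delta}\operatorname{Var}_{(0,\varepsilon_0]}\lambda_\varepsilon .$$

The variation tends to zero with $\varepsilon_0$. We choose $\varepsilon_0$ so that this number is at most $j_1/(4L)$, and then take $j_1$ large. There are now $L$ consecutive indices which are not bad. Along them $\phi_j$ moves in one direction, by more than $2\pi$ in total, in steps of length at most $\pi|\lambda-1|+\delta$. It must enter the arc of Step 3. This contradiction proves Theorem 2.10. ∎

## 6. Proof of the theorems for lattice equations

In each example $m_\varepsilon$ is a bounded function on $|\operatorname{Im}\xi|\le1$ divided by an entire function $\ell_\varepsilon$. The denominators converge locally uniformly to some $\ell_0$, and they grow at least linearly in this strip, uniformly in $\varepsilon$. So $\ell_0$ has finitely many zeros there, and we choose $d$ so that only real ones lie in $|\operatorname{Im}\xi|\le d$. Then Condition 2.8(3) holds, and Rouché's theorem locates the poles. It remains to find the real zeros of $\ell_0$ and the residues.

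In each example a localized solution of (2.1) solves the corresponding advance-delay equation in distributions, and hence classically.

### 6.1. Discrete nonlinear Schrödinger equation

The substitution $u_n(t)=e^{i(\nu-2)t}U(n-vt)$ turns (1.3) into the complex case of (2.1), with $F=F_0$ and

$$m_\varepsilon=1/\ell_\varepsilon,\qquad\ell_\varepsilon(\xi)=\nu-v\xi-2\cos\xi .$$

The points $k_\varepsilon\pm i\varepsilon$ are zeros of $\ell_\varepsilon$ exactly when

$$v=2\sin k_\varepsilon\,\frac{\sinh\varepsilon}{\varepsilon},\qquad\nu=vk_\varepsilon+2\cos k_\varepsilon\cosh\varepsilon.\tag{6.1}$$

In that case

$$1/p_\varepsilon=\ell_\varepsilon'(k_\varepsilon-i\varepsilon)=-2i\varepsilon\cos k_\varepsilon+O(\varepsilon^2).\tag{6.2}$$

**Proof of Theorem 2.4.** By reflection we may take $v=2\sin k$ with $k_0<k<\pi/2$. Keep $v$ fixed, and define $k_\varepsilon\to k$ and $\nu$ by (6.1).

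The function $\ell_0$ has local minima $-2\pi vj$ at the points $k+2\pi j$. It has local maxima $4\cos k-v(\pi-2k+2\pi j)$ at the points $\pi-k+2\pi j$. The maximum with $j=1$ is negative precisely when $(3\pi/2-k)\tan k>1$, that is, when $k>k_0$. So the real zeros of $\ell_0$ are the double zero $k$ and one simple zero $q\in(\pi-k,k+2\pi)$.

The residue $\rho_\varepsilon$ is bounded, so (6.2) gives Condition 2.8(4). Condition 2.9 holds because $q\ne k$. Theorem 2.10 applies. ∎

**Proof of Theorem 2.5.** We let the wavenumber approach the inflection point of the dispersion relation. Choose $s\in(0,1)$ with $\sigma<2+s$. Put $k_\varepsilon=\pi/2-\varepsilon^s$, and define $v,\nu$ by (6.1). Then

$$\ell_0(\pi/2+\xi)=2(\sin\xi-\xi),$$

so the only real zero of $\ell_0$ is the triple zero $\pi/2$. It splits into $k_\varepsilon\pm i\varepsilon$ and a third zero $q_\varepsilon$, which is real by conjugation symmetry. Near $\pi/2$,

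$$\ell_\varepsilon(\xi)=E_\varepsilon(\xi)\big((\xi-k_\varepsilon)^2+\varepsilon^2\big)(q_\varepsilon-\xi),$$

where $E_\varepsilon$ converges uniformly to a holomorphic $E_0$ with $E_0(\pi/2)=1/3$. Comparing with (6.2), we find

$$p_\varepsilon\sim\frac{i}{2\varepsilon^{1+s}},\qquad q_\varepsilon-k_\varepsilon\sim3\varepsilon^s,\qquad\rho_\varepsilon\sim-\frac1{3\varepsilon^{2s}} .$$

Since $s<1$, Conditions 2.8 and 2.9 hold with $k=q=\pi/2$. Also $\alpha^{2\sigma}\sim\varepsilon^{2+s}$. By (2.2), the breathers given by Theorem 2.10 satisfy

$$\|u(t)\|_{\ell^2}^2\le C\alpha^2/\varepsilon\le C\varepsilon^{(2+s)/\sigma-1}\to0 .$$

By (2.3), $\|u(t)\|_{\ell^\infty}\ge\alpha Q(0)/2$ for all $t$. ∎

### 6.2. Fermi–Pasta–Ulam equation

For both real chains we take $F(u)=(V'(u)-u)/\chi$, which satisfies Condition 2.7 with $\sigma=1$. The symbol will have the form

$$m=\frac{\chi P(\xi)}{v^2\xi^2-\omega(\xi)^2},\tag{6.3}$$

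where $\omega\ge0$, $\omega^2$ is an even trigonometric polynomial, $\omega(0)>0$, and $P$ is either $\omega^2$ or $1$.

**Lemma 6.1.** *Let $v_*>0$. Suppose that the positive zeros of $\omega(\xi)-v_*\xi$ are a simple zero $q$ and a double zero $k$, with $\chi\omega''(k)<0$ and $q<4k/3$. Then there are velocities $v_\varepsilon\to v_*$ for which (6.3) satisfies Conditions 2.8 and 2.9. Moreover $\alpha/\varepsilon$ has a positive limit.*

**Proof.** By the Weierstrass preparation theorem, near $(k,v_*)$,

$$v^2\xi^2-\omega^2=E(\xi,v)\big((\xi-k(v))^2+b_0(v)\big),$$

with real analytic $E$, $k(\cdot)$ and $b_0$. Here $E(k,v_*)=-\omega(k)\omega''(k)$, $b_0(v_*)=0$, and $b_0'(v_*)=2v_*k^2/E(k,v_*)\neq0$.

Define $v_\varepsilon$ by $b_0(v_\varepsilon)=\varepsilon^2$. Then $k_\varepsilon$ and $q_\varepsilon$ are analytic in $\varepsilon^2$, so $\lambda_\varepsilon$ has bounded variation. The residue $\rho_\varepsilon$ has a finite nonzero limit. Finally,

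$$p_\varepsilon\sim\frac{i\chi P(k)}{2\varepsilon E(k,v_*)},$$

which is a positive multiple of $i/\varepsilon$. ∎

**Proof of Theorem 2.2.** The strains $u_n=w_{n+1}-w_n$ satisfy

$$\ddot u_n=V'(u_{n+1})-2V'(u_n)+V'(u_{n-1}).$$

Following [12], put $u_n(t)=(-1)^nU(n-vt)$. Since $V'$ is odd, the equation becomes

$$v^2U''(y)=-V'(U(y+1))-2V'(U(y))-V'(U(y-1)).$$

This is (2.1) with the symbol (6.3), where $\omega(\xi)=2|\cos(\xi/2)|$ and $P=\omega^2$.

On $(\pi,3\pi)$ we have $\omega''<0$, and $\omega$ vanishes at both endpoints. So exactly one line through the origin is tangent to this arch. Its slope is $v_*$, and we call the point of contact $k$. By periodicity the line passes strictly above all later arches. On $(0,\pi)$, where $\omega$ decreases from $2$ to $0$, it crosses the graph once, transversally, at some $q<k$. Lemma 6.1 and Theorem 2.10 give the profiles $U$.

The sum $\Sigma(t)=\sum_nu_n(t)$ satisfies $\ddot\Sigma=0$ and $\Sigma(t+1/v)=-\Sigma(t)$, so it vanishes. Hence $w_n=\sum_{j<n}u_j$ is exponentially localized on both sides. It solves (1.1), and $w_{n+1}(t+1/v)=-w_n(t)$. ∎

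### 6.3. Klein–Gordon chain

**Proof of Theorem 2.3.** The substitution $u_n(t)=U(n-vt)$ gives (6.3) with $P=1$ and $\omega^2=1+2\gamma-2\gamma\cos\xi$. We have $\omega'=\gamma\sin\xi/\omega$, and $\omega''$ has the sign of

$$-\gamma\cos^2\xi+(1+2\gamma)\cos\xi-\gamma .$$

So on $(0,\pi)$ the function $\omega''$ has a single zero $\xi_0$, at which $\omega'$ attains its maximum $v_{\max}\le\gamma$.

On $(0,\pi)$ let $T(\xi)=\omega/\omega'-\xi$. Then $T'=-\omega\omega''/(\omega')^2$. Thus $T$ decreases from $+\infty$ to $T(\xi_0)$ and then increases to $+\infty$. It is positive, because $\omega/\omega'>2\tan(\xi/2)>\xi$. The tangent to the graph of $\omega$ at $\xi+2\pi j$ passes through the origin exactly when $T(\xi)=2\pi j$.

For $0<v_*<v_{\max}$, the function $\phi(\xi)=\omega(\xi)-v_*\xi$ has one local minimum and one local maximum in each period, and $\phi(\xi+2\pi)=\phi(\xi)-2\pi v_*$.

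*Hard potentials.* Let $j$ be the least integer with $2\pi j>T(\xi_0)$. Let $\xi_1<\xi_0<\xi_2$ solve $T=2\pi j$. Put $k=\xi_2+2\pi j$ and $v_*=\omega'(k)<v_{\max}$. Then $\omega''(k)<0$, and $\phi$ has the local maximum $0$ at $k$. It follows that $\phi<0$ on $(k,\infty)$.

For $\xi\in(0,\pi)$, the derivative of the phase velocity $\omega(\xi)/\xi$ at the point $\xi+2\pi l$ has the sign of $2\pi l-T(\xi)$. It is negative wherever $\omega'\le0$. So the phase velocity decreases strictly from $+\infty$ on $(0,\xi_1+2\pi j)$, and then increases to $v_*$ at $k$. Hence $\phi$ has exactly one zero $q$ in $(0,k)$, and $q<\xi_1+2\pi j$.

If this zero were multiple, the phase velocity would be stationary at $q$. By the minimality of $j$ this forces $q\equiv\xi_0\pmod{2\pi}$. Then $v_*=\omega'(q)=v_{\max}$, which is false. So $q$ is simple, and Lemma 6.1 applies.

*Soft potentials.* Consider the part of $(0,\xi_0)$ where $\omega'>v_{\max}/3$. Since $\omega\ge1$, the range of $T$ there has length at least

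$$\int_{v_{\max}/3}^{v_{\max}}\frac{dv}{v^2}\ge\frac2\gamma>2\pi .$$

So this part contains a point $\xi_1$ with $T(\xi_1)=2\pi j$ for an integer $j$. Put $k=\xi_1+2\pi j$ and $v_*=\omega'(k)$. Then $\omega''(k)>0$, and $k=\omega(k)/v_*\ge20>6\pi$.

The function $\phi$ has the local minimum $0$ at $k$, so it is positive on $(0,k)$. Its next local maximum is at most $\pi(v_{\max}-v_*)<2\pi v_*$, so all later maxima are negative. Hence it has exactly one more positive zero $q$. This zero is simple, and $k<q<k+2\pi<4k/3$. Lemma 6.1 applies again.

In both cases Theorem 2.10 completes the proof. ∎

### 6.4. Proof of the superposition principle

We integrate backwards from infinity, as in the construction of fast multi-solitons [6]. Each of the three systems has the form $\dot Z=\mathcal AZ+\mathcal BF(u)$. Here $\mathcal B$ is bounded on $\ell^2$, and $e^{t\mathcal A}$ is bounded uniformly in $t$ by conservation of the linear energy or mass. Also $|D^2F(u)|\le C|u|$ near zero.

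Let $u^\Sigma=\sum_ju^j$ and $\mathcal R=F(u^\Sigma)-\sum_jF(u^j)$. Then $|\mathcal R_n|\le C\varepsilon\sum_{j\ne j'}|u_n^j||u_n^{j'}|$. If $t_l\le t_*$ are the finitely many collision times, it follows that

$$\|\mathcal R(t)\|_{\ell^2}\le C\varepsilon^{5/2}\sum_le^{-c\varepsilon|t-t_l|}.$$

We seek $D=Z-\sum_jZ^j$, with first component $D^1$, as a solution of

$$D(t)=-\int_t^\infty e^{(t-t')\mathcal A}\mathcal B\big[\mathcal R+F(u^\Sigma+D^1)-F(u^\Sigma)\big](t')\,dt'.$$

Let $\varpi(t)=e^{L\varepsilon^2(t_*-t)}$ for $t\le t_*$, and $\varpi(t)=e^{-c\varepsilon(t-t_*)}$ for $t\ge t_*$. The term containing $\mathcal R$ is at most $C'\varepsilon^{3/2}\varpi(t)$. For $\|D\|_{\ell^2}\le\varepsilon$, the rest of the bracket is Lipschitz in $D$ with constant $C\varepsilon^2$. Moreover

$$\varepsilon^2\int_t^\infty\varpi\,dt'\le\Big(\frac1L+\frac\varepsilon c\Big)\varpi(t).$$

Take $L$ large and then $\varepsilon$ small. The integral operator is then a contraction on the set of continuous $D$ with $\|D(t)\|_{\ell^2}\le2C'\varepsilon^{3/2}\varpi(t)$ for $t\ge t_*-\tau\varepsilon^{-2}$. Since $\varpi\le e^{L\tau}$ on this interval, Theorem 2.6 follows. ∎

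## 7. A further example and possible generalizations

**Third-order NLS.** Theorem 2.10 is not restricted to lattices. For the equation

$$iu_t+u_{xx}+iu_{xxx}+|u|^2u=0,$$

the substitution $u=e^{i\nu t}U(x-vt)$ gives $1/m=\nu-v\xi+\xi^2-\xi^3$. For suitable $\nu$ and $v$ this equals $((\xi-\frac14)^2+\varepsilon^2)(\frac12-\xi)$, and Conditions 2.7–2.9 hold. This proves the existence of embedded solitons for the equation studied in [5, 23].

**What is not proved.** The argument does not decide whether the breathers have one hump or two. The results of [5, 16] suggest two. It gives no formula for the admissible amplitudes and says nothing about stability. In particular, Theorem 2.6 concerns prepared data only.

**Several resonances.** Every additional resonant wavenumber imposes an additional cancellation condition. This occurs for DNLS with $0<|v|<v_0$, and for FPU potentials that are not even. A count of parameters then suggests that exact breathers of the present type do not exist in general, but we have no proof of this.

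## 8. Notations and abbreviations

- DNLS, FPU, NLS: discrete nonlinear Schrödinger, Fermi–Pasta–Ulam, nonlinear Schrödinger.
- $\varepsilon$, $\alpha$, $Q$: inverse width, amplitude and envelope of a wavepacket, Section 2.2.
- $k_\varepsilon$, $q_\varepsilon$: carrier and resonant wavenumbers; $\lambda_\varepsilon=q_\varepsilon/k_\varepsilon$ and $\kappa=k_\varepsilon/\varepsilon$.
- $\Pi$: the identity in the complex case, and $2\operatorname{Re}$ in the real case.
- $z=(a,b,c)$: growing, decaying and radiating amplitudes, see (3.3).
- $R$: the reversing symmetry, Lemma 3.1.
- $X$, $\Theta$, $\psi$: the turning point and the phases there, Lemma 4.2.
- $\mu$: the amplitude of the radiation, Lemma 4.3.

## References

[1] S. Aubry and T. Cretegny, *Mobility and reactivity of discrete breathers*, Physica D 119 (1998), 34–46.

[2] A. Babin and A. Figotin, *Linear superposition in nonlinear wave dynamics*, Rev. Math. Phys. 18 (2006), 971–1053.

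[3] I. Baldomá, M. Giralt and M. Guardia, *Coorbital homoclinic and chaotic dynamics in the restricted 3-body problem*, arXiv preprint, 2023.

[4] J. Bernier and E. Faou, *Existence and stability of traveling waves for discrete nonlinear Schrödinger equations over long times*, SIAM J. Math. Anal. 51 (2019), 1607–1656.

[5] D. C. Calvo and T. R. Akylas, *On the formation of bound states by interacting nonlocal solitary waves*, Physica D 101 (1997), 270–288.

[6] R. Côte and S. Le Coz, *High-speed excited multi-solitons in nonlinear Schrödinger equations*, J. Math. Pures Appl. 96 (2011), 135–166.

[7] G. Faye and A. Scheel, *Center manifolds without a phase space*, Trans. Amer. Math. Soc. 370 (2018), 5843–5885.

[8] S. Flach and A. V. Gorbach, *Discrete breathers: advances in theory and applications*, Phys. Rep. 467 (2008), 1–116.

[9] S. Flach and K. Kladko, *Moving discrete breathers?*, Physica D 127 (1999), 61–72.

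[10] G. Friesecke and J. A. D. Wattis, *Existence theorem for solitary waves on lattices*, Comm. Math. Phys. 161 (1994), 391–418.

[11] J. Giannoulis and A. Mielke, *The nonlinear Schrödinger equation as a macroscopic limit for an oscillator chain with cubic nonlinearities*, Nonlinearity 17 (2004), 551–565.

[12] G. Iooss and G. James, *Localized waves in nonlinear oscillator chains*, Chaos 15 (2005), 015113.

[13] G. Iooss and K. Kirchgässner, *Travelling waves in a chain of coupled nonlinear oscillators*, Comm. Math. Phys. 211 (2000), 439–464.

[14] G. James and Y. Sire, *Travelling breathers with exponentially small tails in a chain of nonlinear oscillators*, Comm. Math. Phys. 257 (2005), 51–85.

[15] J. Leray and J. Schauder, *Topologie et équations fonctionnelles*, Ann. Sci. École Norm. Sup. 51 (1934), 45–78.

[16] E. Lombardi, *Oscillatory Integrals and Phenomena Beyond All Algebraic Orders*, Lecture Notes in Math. 1741, Springer, 2000.

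[17] R. S. MacKay and S. Aubry, *Proof of existence of breathers for time-reversible or Hamiltonian networks of weakly coupled oscillators*, Nonlinearity 7 (1994), 1623–1643.

[18] A. Mielke, P. Holmes and O. O'Reilly, *Cascades of homoclinic orbits to, and chaos near, a Hamiltonian saddle-center*, J. Dynam. Differential Equations 4 (1992), 95–126.

[19] A. Mielke and C. Patz, *Dispersive stability of infinite-dimensional Hamiltonian systems on lattices*, Appl. Anal. 89 (2010), 1493–1512.

[20] T. Mizumachi, *Asymptotic stability of N-solitary waves of the FPU lattices*, Arch. Ration. Mech. Anal. 207 (2013), 393–457.

[21] D. E. Pelinovsky and V. M. Rothos, *Bifurcations of travelling wave solutions in the discrete NLS equations*, Physica D 202 (2005), 16–36.

[22] A. Stefanov and P. G. Kevrekidis, *Asymptotic behaviour of small solutions for the discrete nonlinear Schrödinger and Klein–Gordon equations*, Nonlinearity 18 (2005), 1841–1857.

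[23] J. Yang and T. R. Akylas, *Continuous families of embedded solitons in the third-order nonlinear Schrödinger equation*, Stud. Appl. Math. 111 (2003), 359–375.

[24] M. I. Weinstein, *Excitation thresholds for nonlinear localized modes on lattices*, Nonlinearity 12 (1999), 673–691.
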